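\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Qa}{\overline{\mathbb{Q}}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\A}{\mathbb{A}}
\newcommand*{\PP}{\mathbb{P}}
\newcommand*{\cA}{\mathcal{A}}
\newcommand*{\cF}{\mathcal{F}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cK}{\mathcal{K}}
\newcommand*{\cS}{\mathcal{S}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}

\title[Sparsity of abelian varieties isogenous to a Jacobian]{The sparsity of abelian varieties over $\Qa$ isogenous to a Jacobian}
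\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a proper closed subvariety of the moduli space of principally polarized abelian varieties of dimension $g$, such as the Torelli locus for $g\geq4$. We prove that, outside finitely many Hecke translates of $X$ and finitely many proper Shimura subvarieties, only $O(H^\epsilon)$ points of bounded degree and height at most $H$ are isogenous to a point of $X$. This strengthens Tsimerman's theorem that some algebraic point is isogenous to no point of $X$, and it gives the optimal exponent in the counting theorem of Masser and Zannier. We also lower their bound for the degree of the field of definition of such a point from $2^{16g^4}$ to $(4g)^{3g^2/2}$.
\end{abstract}

\maketitle

\section{Introduction}

Katz and Oort asked whether, for $g\geq 4$, some abelian variety of dimension $g$ over $\Qa$ fails to be isogenous to a Jacobian. The answer is now known to be yes, and we study the question that comes next: \emph{among abelian varieties over number fields of bounded degree, how rare are those that are isogenous to a Jacobian?}

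Fix $g\geq2$. Let $A_{g,1}$ be the coarse moduli space of principally polarized abelian varieties of dimension $g$, and let $G=g(g+1)/2$ be its dimension. For a closed subvariety $X\subsetneq A_{g,1}$ over $\Qa$, write $\Iso(X)$ for the set of $[A,\lambda]\in A_{g,1}(\Qa)$ such that $A$ is isogenous over $\Qa$ to $B$ for some $[B,\mu]\in X(\Qa)$. The isogeny need not respect polarizations. Jacobians correspond to the case of the closed Torelli locus.

Chai and Oort \cite{CO} deduced from the Andr\'e--Oort conjecture that $\Iso(X)\neq A_{g,1}(\Qa)$, and Tsimerman \cite{T1} proved this unconditionally. Their examples are CM points of uncontrolled degree. Masser and Zannier then found examples of bounded degree, and counted them. Recall that a point is \emph{Hodge generic} if its Mumford--Tate group is $\GSp_{2g}$.

\begin{thm}[\cite{MZ}]\label{MZthm}
Let $X\subsetneq A_{g,1}$ be closed. There is a Hodge generic point outside $\Iso(X)$ defined over a number field of degree at most $2^{16g^4}$. Moreover, let $\rho\colon S\to A_{g,1}$ be a finite cover, let $\Psi$ be a generically finite map from $S$ to $\A^G$, and let $\gamma<1/2$. Then $\rho(\Psi^{-1}(n))$ meets $\Iso(X)$ for only $O(N^{G-\gamma})$ of the points $n\in\{1,\dots,N\}^G$. If $g$ is odd or $g\in\{2,6\}$, any $\gamma<1$ is allowed.
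\end{thm}

Another proof of existence was given by Shankar and Tsimerman \cite{ST}. In a different direction, Tsimerman \cite{T2} proved a density one statement for quotients of abelian varieties of dimension less than $2g$.

These arguments choose a parameter space and discard the parameters at which the abelian variety is not sufficiently generic. The bound obtained is then no better than the bound for the discarded set. Our approach is to cover the bad points by a small number of subvarieties of bounded degree, using the determinant method, and then to show by monodromy that these subvarieties are single points. No parameter space is needed.

Let $\Ht$ be the multiplicative Weil height on $A_{g,1}$ and $T_m$ the Hecke correspondence of primitive isogenies with multiplier $m$; both are defined in Section 2. We prove the following.

\begin{thm}\label{main}
Let $X\subsetneq A_{g,1}$ be a closed subvariety over $\Qa$, and let $d\geq1$ and $\epsilon>0$. There is a closed subvariety $X'\subsetneq A_{g,1}$ with the following property. For $H\geq1$, all but $O(H^\epsilon)$ of the points
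$$y\in A_{g,1}(\Qa)\smallsetminus X'\quad\text{with}\quad[\Q(y):\Q]\leq d,\quad\Ht(y)\leq H$$
are Hodge generic and lie outside $\Iso(X)$. One can take
$$X'=Z\cup T_1(X)\cup\dots\cup T_M(X)$$
for some $M$, where $Z$ is a finite union of proper Shimura subvarieties depending only on $g,d,\epsilon$.
\end{thm}

Something has to be removed, since $X$ and its Hecke translates may contain a positive power of $H$ such points. The result is uniform: $M$ and the implied constant depend on $X$ only through the degree of a form with rational coefficients that vanishes on $X$ and not on $A_{g,1}$. In families we obtain the following.

\begin{cor}\label{families}
Let $X$ be as above and $\epsilon>0$. Let $S$ be an irreducible variety of dimension $r\geq1$ over $\Qa$, with quasi-finite morphisms $\rho\colon S\to A_{g,1}$ and $\Psi\colon S\to\A^r$. For $n\in\{1,\dots,N\}^r$ put $S_n=\rho(\Psi^{-1}(n))$.
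\begin{enumerate}
\item Suppose that $\rho(S)$ contains a Hodge generic point and is not contained in any $T_m(X)$. Then for all but $O(N^{r-1}+N^\epsilon)$ values of $n$, every point of $S_n$ is Hodge generic and lies outside $\Iso(X)$.
\item The set $S_n$ contains a Hodge generic point of $\Iso(X)$ for only $O(N^{\dim X}+N^\epsilon)$ values of $n$.
\end{enumerate}
\end{cor}

Taking $r=G$, we see that Theorem \ref{MZthm} holds with $\gamma=1$ for every $g$. This is optimal, because $X$ may contain $S_n$ for all $n$ in a hyperplane. For the Torelli locus, (2) bounds the Hodge generic exceptions by $O(N^{3g-3})$ out of $N^{g(g+1)/2}$. For one-parameter families, (1) leaves $O(N^\epsilon)$ exceptions for every $\epsilon>0$. An economical choice of $\Psi$ improves the other half of Theorem \ref{MZthm}.

\begin{cor}\label{degree}
For every closed $X\subsetneq A_{g,1}$ there is a Hodge generic principally polarized abelian variety of dimension $g$, defined over a number field of degree at most $(4g)^{3g^2/2}$, which is not isogenous over $\Qa$ to any member of $X$.
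\end{cor}

One would like to replace $O(H^\epsilon)$ by $0$ in Theorem \ref{main}, so that the points of bounded degree in $\Iso(X)$ are not Zariski dense. We do not prove this. For $g=2$ and $X$ the locus of products, it contains a weak form of the Frey--Mazur conjecture: the surfaces obtained by gluing two elliptic curves over $\Q$ along Galois-isomorphic torsion would not be dense in $A_{2,1}$.

Several ideas below come from earlier work. Lemmas \ref{few} and \ref{smallisogeny} are the argument of \cite{MZ}, made uniform by Orr's height bound as in \cite{T2}. Isogeny estimates were combined with point counting on covers of curves in \cite{EEHK} and \cite{Fu}. The use of monodromy to force the subvarieties of a cover to have large degree is due to Ellenberg, Lawrence and Venkatesh \cite{ELV}, who applied it to integral points; see also \cite{BM}.

Section 2 collects the results that we quote. In Section 3 we construct the subvarieties of bounded degree and study their monodromy. Section 4 proves Theorem \ref{main}, and Section 5 the corollaries.

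\section{Notation and Background}

\subsection{Heights and degrees}
Varieties are reduced, but may be reducible. Given an ample line bundle on a projective variety, the \emph{degree} of a subvariety is the sum of the degrees of the closures of its geometric irreducible components. Given also a height $\Ht$, we write $V(d,H)$ for the set of $y\in V(\Qa)$ with $[\Q(y):\Q]\leq d$ and $\Ht(y)\leq H$. We always assume $H\geq1$.

Let $A^*$ be the Satake compactification of $A_{g,1}$ over $\Q$. Fix a projective embedding over $\Q$ by a power $L$ of the Hodge bundle $\omega$, and let $\Ht$ be the absolute multiplicative Weil height in this embedding. On a variety finite over $A^*$ we use the pullbacks of $L$ and $\Ht$.

Let $\cA$ be the fine moduli space over $\Q$ of principally polarized abelian varieties with a symplectic similitude $(\Z/4\Z)^{2g}\cong A[4]$. It is smooth, and finite over $A_{g,1}$ of some degree $\nu$.

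The complex points of $A_{g,1}$ that are not Hodge generic form the union of the countably many proper Shimura subvarieties. Hence an irreducible subvariety either lies in one of these, or has a Zariski dense set of Hodge generic complex points.

\subsection{Hecke translates}
An isogeny is \emph{primitive} if it is not divisible by an integer greater than $1$. For $y=[A,\lambda]$, let $T_m(y)$ be the set of $[B,\mu]$ for which there is a primitive isogeny $\phi\colon A\to B$ with $\phi^*\mu=m\lambda$. This relation is symmetric, as one sees by using $m\phi^{-1}$. The kernels of these isogenies form the set $\cK_m$ of maximal isotropic subgroups of $A[m]$ that contain $A[p]$ for no prime $p$. Each has order $m^g$. Put $T_m(X)=\bigcup_{x\in X}T_m(x)$.

\begin{lemma}\label{hecke}
\leavevmode
\begin{enumerate}
\item Let $y$ be Hodge generic. A point $x$ isogenous to $y$ lies in $T_m(y)$ for a unique $m$, and $m^g$ is the least degree of an isogeny from $y$ to $x$. The map $\cK_m\to T_m(y)$ is bijective.
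\item Every orbit of $\Sp_{2g}(\hat\Z)$ on $\cK_m$ has at least $m^g/2$ elements.
\item If $X$ is closed, then $T_m(X)$ is closed, has the same dimension, and is defined over any field of definition of $X$. Also $\deg T_m(X)\leq m^{4g^2}\deg X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $\mathrm{End}(A)=\Z$. So the N\'eron--Severi group of $A$ is $\Z\lambda$, and $\Hom(A,B)$ is infinite cyclic whenever $B$ is isogenous to $A$. Its two generators are the only primitive isogenies $A\to B$, and they have the same kernel.

(2) Let $K\in\cK_m$. If $K$ were killed by $m/p$ for a prime $p\mid m$, then $K\subset pA[m]$, and so $K=K^\perp\supset A[p]$. Hence $K$ contains an element of order $m$. The symplectic group is transitive on the elements of order $m$, and there are at least $m^{2g}/\zeta(2g)\geq m^{2g}/2$ of them. They are covered by the translates of $K$, each of which has $m^g$ elements. (A similar count appears in \cite{T2}.)

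(3) The coarse moduli space of primitive isogenies with multiplier $m$ has two finite maps to $A_{g,1}$, defined over $\Q$. Their fibres have at most $\#\cK_m\leq m^{4g^2}$ points, since a subgroup of $A[m]$ has $2g$ generators. The maps extend to finite maps of Baily--Borel compactifications, and the two pullbacks of $L$ are isomorphic because an isogeny identifies invariant differentials. Since $A_{g,1}$ is normal, every component of the preimage of an irreducible closed subvariety surjects onto it. The claims now follow from the projection formula.
\end{proof}

We use the isogeny estimate of Masser and W\"ustholz in the following form.

\begin{thm}[\cite{MW}, \cite{GR}]\label{MW}
There are $c,\kappa\geq1$, depending only on $g$ and the chosen embedding, such that isogenous points $x,y\in A_{g,1}(\Qa)$ are related by an isogeny of degree at most
$$c\,\bigl([\Q(x,y):\Q]\,(1+\log\Ht(y))\bigr)^\kappa.$$
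\end{thm}

The cited estimates are polynomial in the Faltings height and in the degree of a field over which the two abelian varieties are isogenous. To obtain the form above, lift $x$ and $y$ to $\cA$. This multiplies the degree of the field by at most $\nu^2$, and makes all homomorphisms rational \cite{Si}. The stable Faltings height of $y$ is $O(1+\log\Ht(y))$ by \cite{Fa}.

\subsection{Counting in the Siegel space}
Let $u\colon\mathbb{H}_g\to A_{g,1}(\C)$ be the uniformization and $\cF$ the Siegel fundamental domain. By \cite{PS}, the restriction of $u$ to $\cF$ is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. Suppose that $\tau,\tau'\in\cF$ and $u(\tau')\in T_m(u(\tau))$. Then $\tau'=\gamma\tau$ for an integer matrix $\gamma\in\GSp_{2g}(\Q)^+$ of determinant $m^g$. Orr's theorem \cite[Theorem 1.1]{Or} says that
\begin{equation}\label{orr}
\text{the entries of $\gamma$ are $O_g(m^g)$, uniformly in $\tau$ and $\tau'$.}
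\end{equation}

We also need a variant of the Pila--Wilkie theorem, and the Ax--Lindemann theorem.

\begin{thm}[{\cite[Corollary 7.2]{HP}}]\label{PW}
Given a definable family of subsets of $\R^a\times\R^b$ and $\eta>0$, there is a constant $c$ with the following property. Let $E$ be a member of the family and $R\geq1$. Let $\Sigma\subset E$ consist of pairs $(\gamma,z)$ with $\gamma\in\Q^a$ of height at most $R$. If more than $cR^\eta$ values of $z$ occur in $\Sigma$, then there is a continuous path $(\gamma(s),z(s))$, $0\leq s\leq1$, in $E$ such that $\gamma(s)$ is semialgebraic, $z(s)$ is nonconstant, and $z(0)$ occurs in $\Sigma$.
\end{thm}

\begin{thm}[{\cite[Theorem 6.1]{PT2}, with \cite[Lemma 4.1]{PT1}}]\label{AL}
Let $X\subset A_{g,1}$ be closed. The image under $u$ of a real analytic, semialgebraic arc in $u^{-1}(X)$ lies in a positive dimensional weakly special subvariety contained in $X$.
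\end{thm}

Since the adjoint group of $\GSp_{2g}$ is simple, the only positive dimensional weakly special subvariety through a Hodge generic point is $A_{g,1}$ itself.

\subsection{The determinant method}
We need an auxiliary polynomial whose degree depends polynomially on that of the variety. Building on work of Heath-Brown, Salberger and Walsh, one was constructed by Castryck, Cluckers, Dittmann and Nguyen.

\begin{thm}[{\cite[\S3.1]{CCDN}}]\label{det}
Let $w\geq1$ and $R\geq1$, and let $W\subset\PP^{w+1}$ be an irreducible hypersurface over $\Q$ of degree $\delta$. There is a form over $\Q$ of degree
$$O_w\Bigl(\delta^4R^{(w+1)/(w\delta^{1/w})}+\delta\log R\Bigr)$$
which vanishes at all rational points of $W$ of height at most $R$, but not on $W$.
\end{thm}

In \cite{CCDN} the main term has a further factor $b(f)\|f\|^{-1/(w\delta^{1+1/w})}$, where $f$ is a primitive equation for $W$ and $b(f)\ll\max(\delta^{-2}\log\|f\|,1)$. This factor is $O_w(1)$.

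\section{Producing Subvarieties of Small Degree}

We first show that points of bounded degree and height lie on few subvarieties of bounded degree. Two uniformities will matter. The bound $D$ must not depend on the ambient variety, because we shall pass to a cover chosen in terms of $D$. The count must be polynomial in $\deg V$, because $V$ will run through Hecke translates.

\begin{prop}\label{cover}
Given $n,d\geq1$ and $\epsilon>0$, there are constants $D$ and $a$ with the following property. Let $P$ be a projective variety over $\Q$ of dimension at most $n$, with an ample line bundle $L$ and an associated height $\Ht$. For every closed $V\subset P$ defined over $\Q$, the set $V(d,H)$ is covered by
$$O\bigl((\deg V)^aH^\epsilon\bigr)$$
irreducible closed subvarieties of $V_{\Qa}$ of degree at most $D$. Points are allowed as subvarieties. The implied constant is independent of $V$ and $H$.
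\end{prop}

\begin{proof}
We begin with $d=1$. Choose $D$ so large that $\theta=2D^{-1/n}$ satisfies $5^n\theta\leq\epsilon$. Embed $P$ in a projective space by some power $L^e$. The points of $P(1,H)$ then have projective height $O(H^e)$.

Let $W\subset P_{\Qa}$ be irreducible and closed, of dimension $w$ and degree $\delta>D$. Then $w\geq1$, and the projective degree of $W$ is $\delta_1=e^w\delta$. We claim that
\begin{equation}\label{step}
W(1,H)\text{ lies in a closed subset $W'\subsetneq W$ with }\deg W'\ll\delta^5H^\theta.
\end{equation}
If $W$ is not defined over $\Q$, take for $W'$ its intersection with a distinct conjugate and use B\'ezout's theorem. So assume that $W$ is defined over $\Q$.

Let $\Phi$ be the Chow form of $W$. It has degree $\delta_1$ in each of $w+1$ linear forms, and vanishes exactly when they have a common zero on $W$. For linear forms $\ell_0,\dots,\ell_{w+1}$ put
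$$f(s)=\Phi(\ell_1,\dots,\ell_w,\ell_{w+1}-s\ell_0).$$
For general $\ell_i$, Bertini's theorem shows that $f$ has $\delta_1$ distinct roots. The product of the coefficient of $s^{\delta_1}$ and the discriminant is therefore a nonzero polynomial, of degree $O(\delta^2)$, in the coefficients of the $\ell_i$. Choose integer coefficients of size $O(\delta^2)$ at which it does not vanish.

Then $\ell_0,\dots,\ell_w$ have no common zero on $W$, so $\ell=(\ell_0:\dots:\ell_{w+1})$ is a finite morphism on $W$. Its image is an irreducible hypersurface over $\Q$ of degree at most $\delta_1$. It meets the line $z_1=\dots=z_w=0$ in exactly $\delta_1$ points, so its degree is $\delta_1$.

The points of $\ell(W(1,H))$ have height at most $R=O(\delta^2H^e)$, and
$$\frac{w+1}{w\delta_1^{1/w}}\leq\frac{2}{e\,\delta^{1/n}}\leq\frac{\theta}{e}.$$
As $\delta^{4/\delta^{1/n}}$ is bounded in terms of $n$, Theorem \ref{det} gives a form of degree $O(\delta^4H^\theta)$ that vanishes at these points but not on $\ell(W)$. Its pullback cuts out the required $W'$. This proves \eqref{step}.

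Now start with the list of geometric components of $V$. Replace each member $W$ of degree greater than $D$ by the components of $W'$, and repeat. Dimensions drop at each replacement, so after $n$ rounds all members have degree at most $D$. If the sum of the degrees is $\Delta$ before a round, it is $O(\Delta^5H^\theta)$ afterwards. The final list thus has $O((\deg V)^{5^n}H^{5^n\theta})$ members. This settles the case $d=1$.

For general $d$, it suffices to treat the points of degree exactly $j$, for each $j\leq d$. The line bundle $L_j=L\boxtimes\dots\boxtimes L$ on $P^j$ descends to an ample line bundle on $\Sym^jP$, since stabilizers in the symmetric group act trivially on its fibres. The conjugates of a point $y\in V(d,H)$ of degree $j$ define a rational point of $\Sym^jV$ of height $O(H^j)$. Also $\deg\Sym^jV\ll(\deg V)^j$.

Apply the case already proved to $\Sym^jV\subset\Sym^jP$, with $nd$ and $\epsilon/d$ in place of $n$ and $\epsilon$. We obtain an acceptable number of subvarieties $W$ of degree at most some $D'=D'(n,d,\epsilon)$. The preimage of $W$ in $V^j$ has at most $j!$ components $\widetilde W$, each of degree at most $j!D'$. Their images under the first projection $p_1$ cover the points $y$ in question. Finally, let $w=\dim\widetilde W$ and $v=\dim p_1(\widetilde W)$. Since $p_1^*L$ and $L_j-p_1^*L$ are nef,
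$$\deg\widetilde W\geq(p_1^*L)^v\cdot L_j^{w-v}\cdot\widetilde W\geq\deg p_1(\widetilde W).$$
The last inequality holds because the middle term is $\deg p_1(\widetilde W)$ times the degree of a general fibre. So we may take $D=d!D'$.
\end{proof}

Next we bound the monodromy of these subvarieties from below. For an irreducible closed $C\subset\cA_\C$, let $\Pi_C\subset\Sp_{2g}(\hat\Z)$ be the closure of the monodromy group of the universal abelian scheme over the smooth locus of $C$. It is defined up to conjugacy, and is unchanged if the smooth locus is replaced by a nonempty Zariski open subset.

\begin{lemma}\label{monodromy}
For every $D$ there are an integer $I_D$ and a finite union $Z_D\subset A_{g,1}$ of proper Shimura subvarieties with the following property. If $C\subset\cA_\C$ is irreducible and closed, of positive dimension and degree at most $D$, then either $C$ maps into $Z_D$, or $[\Sp_{2g}(\hat\Z):\Pi_C]\leq I_D$.
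\end{lemma}

\begin{proof}
By the theory of Chow varieties, the subvarieties $C$ are the fibres of finitely many algebraic families $\mathcal{C}\to\mathcal{B}$ with $\mathcal{B}$ irreducible. Using generic smoothness, generic topological triviality \cite[Corollaire 5.1]{Ve} and Noetherian induction, we subdivide the bases. We may then assume that each $\mathcal{C}$ has a Zariski open subset which is a topological fibre bundle over $\mathcal{B}$ with nonempty smooth fibres. The conjugacy class of $\Pi_C$ is now constant in each family.

Suppose that some fibre $C$ of a family contains a Hodge generic point. The identity component of the Zariski closure of its monodromy group is normal in $\Sp_{2g}$ by \cite[Theorem 1]{An}. It is nontrivial by the theorem of the fixed part, since $C\to A_{g,1}$ is nonconstant. So the monodromy group is a finitely generated Zariski dense subgroup of $\Sp_{2g}(\Z)$. By strong approximation \cite{No}, such a group has open closure in $\Sp_{2g}(\hat\Z)$. Let $I_D$ bound the finitely many indices that arise in this way.

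In each remaining family, $\mathcal{C}$ maps into the union of the proper Shimura subvarieties. There are countably many of these, so each irreducible component of $\mathcal{C}$ maps into a single one. Let $Z_D$ be the union of the finitely many so obtained.
\end{proof}

\section{Proof of Theorem \ref{main}}

Choose a form $F$ with rational coefficients that vanishes on $X$ and its conjugates, but not on $A_{g,1}$. Let $X_0\supset X$ be its zero locus in $A_{g,1}$. In this section, constants depend on $X$ only through $\deg F$. We first show that $X_0$ contains few points of a Hodge generic Hecke orbit.

\begin{lemma}\label{few}
For every $\eta>0$ we have $\#(T_m(y)\cap X_0)\ll_\eta m^\eta$, uniformly for $m\geq1$ and Hodge generic $y\in A_{g,1}(\C)$.
\end{lemma}

\begin{proof}
Write $y=u(\tau)$ with $\tau\in\cF$. The sets
$$E=\{(\gamma,z)\in\GSp_{2g}(\R)^+\times\cF: z=\gamma\tau,\ F(u(z))=0\}$$
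form a definable family, with $\tau$ and the coefficients of $F$ as parameters. By \eqref{orr}, each point of $T_m(y)\cap X_0$ gives a pair $(\gamma,z)\in E$ with $\gamma$ integral of height $O(m^g)$. Distinct points give distinct $z$.

Apply Theorem \ref{PW} with exponent $\eta/g$. If the asserted bound fails, we get a nonconstant, continuous, semialgebraic path $z(s)=\gamma(s)\tau$ in $u^{-1}(X_0)$ with $u(z(0))\in T_m(y)$. Let $[0,s_0]$ be the largest initial interval on which $z$ is constant. For $s_1$ slightly larger than $s_0$, the image of $(s_0,s_1)$ is a real analytic arc with $z(0)$ in its closure. By Theorem \ref{AL}, $X_0$ contains a positive dimensional weakly special subvariety through $u(z(0))$. This point is isogenous to $y$, hence Hodge generic. So $X_0=A_{g,1}$, a contradiction.
\end{proof}

We apply this twice, first to Galois orbits and then to monodromy orbits.

\begin{lemma}\label{smallisogeny}
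If $y\in A_{g,1}(d,H)$ is Hodge generic and lies in $T_m(X_0)$, then $m\ll_d(1+\log H)^{2\kappa}$.
\end{lemma}

\begin{proof}
Take $x\in T_m(y)\cap X_0$. Its conjugates over $\Q(y)$ lie in the same set, so $[\Q(x,y):\Q]\ll_d m^{1/(2\kappa)}$ by Lemma \ref{few}. Lemma \ref{hecke}(1) and Theorem \ref{MW} give $m\leq m^g\ll_d m^{1/2}(1+\log H)^\kappa$.
\end{proof}

\begin{lemma}\label{nosmall}
For every $D$ there is an $M$ with the following property. If $m>M$, then $T_m(X_0)$ contains no irreducible closed subvariety of positive dimension and degree at most $D$ passing through a Hodge generic point.
\end{lemma}

\begin{proof}
Suppose that $T_m(X_0)$ contains such a subvariety, and let $C$ be a component of its preimage in $\cA_\C$. Then $\deg C\leq\nu D$, and $C$ does not map into $Z_{\nu D}$. So $\Pi_C$ has index at most $I_{\nu D}$.

Let $C^\circ$ be the smooth locus of $C$, and let $C_m\to C^\circ$ be the finite \'etale cover with fibres $\cK_m$. Dividing by the tautological subgroup defines a morphism $q\colon C_m\to A_{g,1}$. By our assumption and the symmetry of $T_m$, the closed set $q^{-1}(X_0)$ surjects onto $C^\circ$. It therefore contains a connected component of $C_m$.

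Take a point of $C^\circ$ with Hodge generic image $y$. The fibre of this component over it is a $\Pi_C$-orbit in $\cK_m$. By Lemma \ref{hecke}(1), the orbit injects into $T_m(y)\cap X_0$. Lemmas \ref{hecke}(2) and \ref{few} now give
$$\frac{m^g}{2I_{\nu D}}\leq\#(T_m(y)\cap X_0)\ll m^{1/2},$$
which bounds $m$.
\end{proof}

It remains to control the points that are not Hodge generic. We lift them to finitely many covers of large degree, by a version of Serre's Frattini argument \cite[\S10.6]{Se}.

\begin{prop}\label{nongeneric}
Given $d$ and $\epsilon>0$, there is a finite union $Z$ of proper Shimura subvarieties such that only $O(H^\epsilon)$ points of $A_{g,1}(d,H)\smallsetminus Z$ fail to be Hodge generic.
\end{prop}

\begin{proof}
Let $D$ be given by Proposition \ref{cover} for the parameters $(G,\nu d,\epsilon)$. Put $Z=Z_D$ and $I=DI_D$. Write $\cG=\GSp_{2g}(\Z_3)$ and $\cS=\Sp_{2g}(\Z_3)$.

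The group $\cS$ is topologically finitely generated, so it has finitely many open subgroups of index at most $I$. Choose an open pro-$3$ subgroup $\cS_1$ contained in all of them. The closure $\cS_2$ of its commutator subgroup is open, since the Lie algebra of $\cS$ is perfect. The Frattini subgroup $\cS_3$ of $\cS_2$ is also open. Choose an open normal subgroup $\cG_0\subset\cG$ with $\cG_0\cap\cS\subset\cS_3$.

Let $\Gamma\subset\cG$ be a closed subgroup containing no open subgroup of $\cS$. We claim that $U=\Gamma\cG_0$ satisfies
\begin{equation}\label{index}
[\cS:\cS\cap U]>I.
\end{equation}
Otherwise $\cS_1\subset\Gamma\cG_0$. Taking commutators gives $\cS_2\subset(\Gamma\cap\cS)\cG_0$, and hence $\cS_2=(\Gamma\cap\cS_2)\cS_3$. The defining property of the Frattini subgroup then gives $\cS_2\subset\Gamma$, a contradiction.

There are finitely many subgroups $U\supset\cG_0$ satisfying \eqref{index}. For each of them, the $3$-adic Tate module defines a finite \'etale cover $\cA_U\to\cA$ over $\Q$ with fibre $\cG/U$. Let $P_U$ be the normalization of $A^*$ in $\cA_U$. By Proposition \ref{cover}, the set $P_U(\nu d,H)$ is covered by $O(H^\epsilon)$ irreducible subvarieties of degree at most $D$.

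Now let $y\in A_{g,1}(d,H)\smallsetminus Z$ fail to be Hodge generic. Lift it to $y'\in\cA(\nu d,H)$, and let $\Gamma\subset\cG$ be the image of the absolute Galois group of $\Q(y')$ acting on the Tate module. An open subgroup of $\Gamma$ lies in the Mumford--Tate group of $y$ \cite{De}. The Mumford--Tate group contains the scalars and is not $\GSp_{2g}$, so it does not contain $\Sp_{2g}$. Hence $\Gamma$ contains no open subgroup of $\cS$, and so it lies in one of our groups $U$. Thus $y'$ lifts to a point of $\cA_U$ defined over $\Q(y')$. This lift lies on one of the subvarieties above, say $W$.

It suffices to show that $W$ is a point. If it is not, let $C$ be the image of $W\cap\cA_U$ in $\cA$, and let $k$ be the degree of $W\cap\cA_U\to C$. Then $k\deg C=\deg W\leq D$. Since $y\notin Z_D$, Lemma \ref{monodromy} shows that $\Pi_C$ has index at most $I_D$. Over the smooth locus of $C$, the variety $W$ is a connected component of the \'etale cover, so $k$ is the size of a $\Pi_C$-orbit on $\cG/U$. As $\cS$ is normal in $\cG$, every $\cS$-orbit on $\cG/U$ has size $[\cS:\cS\cap U]>I$. Therefore $k>I/I_D=D$, a contradiction.
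\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Z$ from Proposition \ref{nongeneric}. Take $D$ and $a$ from Proposition \ref{cover} for the parameters $(G,d,\epsilon/2)$, and then take $M$ from Lemma \ref{nosmall}. By Lemma \ref{hecke}(3), the set $X'=Z\cup\bigcup_{m\leq M}T_m(X)$ is a proper closed subvariety.

In view of Proposition \ref{nongeneric}, we need only count the Hodge generic points $y\in A_{g,1}(d,H)\smallsetminus X'$ that lie in $\Iso(X)$. By Lemma \ref{hecke}(1), such a point lies in some $T_m(X)\subset T_m(X_0)$. By the definition of $X'$ and Lemma \ref{smallisogeny},
\begin{equation}\label{range}
M<m\ll(1+\log H)^{2\kappa}.
\end{equation}

Fix $m$ in this range, and let $V$ be the closure of $T_m(X_0)$ in $A^*$. It is defined over $\Q$ and has degree $O(m^{4g^2})$. By Proposition \ref{cover}, the set $V(d,H)$ is covered by $O(m^{4g^2a}H^{\epsilon/2})$ irreducible subvarieties of $V$ of degree at most $D$. By Lemma \ref{nosmall}, any of these that contains a Hodge generic point consists of that point alone. Summing over the range \eqref{range}, we find that the number of points $y$ is
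$$\ll(1+\log H)^{2\kappa(4g^2a+1)}H^{\epsilon/2}\ll H^\epsilon.$$
This proves the theorem, with the uniformity stated after it.
\end{proof}

\section{Proofs of Corollaries \ref{families} and \ref{degree}}

\begin{proof}[Proof of Corollary \ref{families}]
The data $S,\rho,\Psi$ are defined over a number field, and the fibres of $\rho$ and $\Psi$ have bounded cardinality. Divide $S$ into finitely many locally closed pieces, on each of which the affine coordinates of $\rho(s)$ satisfy polynomial equations whose coefficients are polynomials in $\Psi(s)$ with no common zero. This is possible by Noetherian induction, as $\Psi$ is quasi-finite. It follows that there are $d,b,c$ with $S_n\subset A_{g,1}(d,cN^b)$ for all $n\in\{1,\dots,N\}^r$.

Apply Theorem \ref{main} with $d$ and $\epsilon/b$. Each point of $A_{g,1}$ lies in a bounded number of the sets $S_n$, so the exceptional points outside $X'$ account for $O(N^\epsilon)$ values of $n$.

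In case (1), $\rho^{-1}(X')$ is a proper closed subset of $S$. So the remaining bad $n$ lie in a fixed subvariety of $\A^r$ of dimension at most $r-1$. In case (2), $Z$ contains no Hodge generic point. So the remaining bad $n$ lie in the closure of $\Psi(\rho^{-1}(\bigcup_{m\leq M}T_m(X)))$, which has dimension at most $\dim X$. A fixed affine variety of dimension $k$ contains $O(N^k)$ points of $\{1,\dots,N\}^r$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{degree}]
Let $\cA^*$ be the Satake compactification of $\cA$ over $\Q$. The fourth powers of the theta constants with half-integral characteristics are modular forms of weight $2$ and level $4$. They have no common zero on the Satake compactification \cite[Chapter V]{Ig}. So the ample line bundle $\omega^2$ on $\cA^*$ is globally generated over $\C$, and hence over $\Q$. A general choice of $G+1$ sections over $\Q$ defines a finite morphism $\Psi\colon\cA^*\to\PP^G$.

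Apply Corollary \ref{families}(1) to a geometric component $S$ of $\cA\cap\Psi^{-1}(\A^G)$. Since $\Psi(S)$ contains a dense open set, $S_n$ is nonempty for all but $O(N^{G-1})$ values of $n$. We obtain a point of $\cA$, lying over a rational point of $\PP^G$, whose image in $A_{g,1}$ is Hodge generic and outside $\Iso(X)$. As $\cA$ is a fine moduli space, the abelian variety is defined over a field of degree at most $\deg\Psi$.

Now $\deg\Psi=2^G\cdot\#\GSp_{2g}(\Z/4\Z)\cdot v_g$, where $v_g$ is the top self-intersection of $\omega$ on the compactified moduli stack. By Hirzebruch--Mumford proportionality \cite{vdG},
$$v_g=\frac{G!}{2^g}\prod_{j=1}^g\frac{|\zeta(1-2j)|}{(2j-1)!!}=\frac{G!}{2^g(2\pi^2)^G}\prod_{j=1}^g\zeta(2j)\,(j-1)!.$$
We have $\#\GSp_{2g}(\Z/4\Z)\leq2^{4g^2+2g+1}$ and $\prod_j\zeta(2j)<2$. We also have $G!\leq g^{g^2+g}$ and $\prod_j(j-1)!\leq g^{(g^2-g)/2}$. Therefore
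$$\deg\Psi\leq2^{4g^2+g+2}\,\pi^{-g^2-g}\,g^{(3g^2+g)/2}=(4g)^{3g^2/2}\cdot4g^{g/2}(2/\pi)^{g^2+g}.$$
Since $g\leq2^{g-1}$ and $(2/\pi)^2<1/2$, we get $4g^{g/2}(2/\pi)^{g^2+g}\leq2^{2-g}\leq1$, which gives the stated bound.
\end{proof}

\end{document}
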